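\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\g}{\mathfrak g}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}

\title{Kontsevich Classes of Cyclic $A_\infty$-Algebras\\ and Dynkin Diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an ADE dichotomy for the classes on $\M_{g,n}$ which Kontsevich attached to finite-dimensional cyclic $A_\infty$-algebras. A connected algebra either has Dynkin type, and then its classes are polynomials in the $\kappa$ classes in every degree, or has no class of cohomological degree less than $2g-2+n$. Non-semisimple algebras of Dynkin type do contribute below this bound. It follows that, for all $g$ and $n$, the tautological classes spanned by Kontsevich's construction are exactly the polynomials in the $\kappa$ classes.
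\end{abstract}

\section{Introduction}

This paper is concerned with the cohomology classes
\[
Z_A=\sum_i Z_A^i,\qquad Z_A^i\in H^i(\M_{g,n}),
\]
which Kontsevich \cite{K2} attached to a finite-dimensional $\Z/2$-graded $A_\infty$-algebra $A$ with an even invariant inner product, and with the question of which classes arise in this way. The operations of $A$ are used as Feynman rules, and the resulting amplitudes form a cocycle on the complex of ribbon graphs. Throughout, $n\geq1$ and
\[
\chi:=2g-2+n>0 .
\]

One-dimensional algebras are well understood. Their structure constants are the variables $s_*$ of the Kontsevich matrix model \cite{K1}, and their classes are combinations of the combinatorial cycles $W_{m_*}$ formed by graphs with prescribed odd valences. A theorem of Di~Francesco, Itzykson and Zuber \cite{DFIZ}, extended by Fiorenza and Murri \cite{FM}, compares these cycles with the $\psi$ classes. Arbarello and Cornalba \cite{AC} drew from it conjectural expressions of the $W_{m_*}$ as polynomials in the $\kappa$ classes, and Igusa \cite{Ig} and Mondello \cite{Mo} proved that such expressions exist.

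Algebras of higher dimension, alluded to in \cite[Remark 2.1]{FM}, are far more varied: they include the endomorphism algebras of matrix factorizations and of sheaves on even-dimensional Calabi--Yau manifolds. Hamilton and Lazarev \cite{HL} proved that $Z_A$ is a homotopy invariant, and Amorim and Tu \cite{AT} that it takes tensor products to cup products. These results do not say what the classes are.

We show that the answer is governed by representation type. Every $Z_A$ is a sum of classes of \emph{connected} algebras, meaning that $H(A)$ is unital and has no non-trivial central idempotent. Let $\T(A)$ be the triangulated category of direct summands of twisted complexes over such an algebra. We also allow $A$ to be a category, the holes of the graphs being labelled by its objects.

\begin{mainthm}
Let $A$ be a connected finite-dimensional cyclic $A_\infty$-algebra or category over an algebraically closed field of characteristic zero.
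\begin{enumerate}
\item[(a)] Suppose that $\T(A)$ has finitely many indecomposable objects, so that its Auslander--Reiten tree is an ADE diagram, with Coxeter number $h$. Then $Z^i_A$ is a polynomial in the $\kappa$ classes for every $i$, and
\[
Z_A^i=0\qquad\text{for } i<\Bigl(1-\frac2h\Bigr)\chi .
\]
For the diagrams $A_{2l}$, $E_6$ and $E_8$ one has $Z_A=0$.
\item[(b)] Otherwise $Z_A^i=0$ for $i<\chi$.
\end{enumerate}
\end{mainthm}

No smoothness or semisimplicity is assumed. Case (a) is not confined to simple algebras: for every $j\geq2$ there is a structure on the dual numbers with a non-zero class in degree $i=(1-1/j)\chi$.

The tautological ring of $\M_{g,n}$ lies entirely in cohomological degrees less than $\chi$. Hence, for all $g$ and $n$,
\begin{equation}\label{eq:span}
\operatorname{span}\{Z_A^i\}_{A,i}\ \cap\ \{\text{tautological classes}\}
=\{\text{polynomials in the $\kappa$ classes}\}.
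\end{equation}
We do not decide whether the algebras of case (b) can have non-zero classes in degrees $i\geq\chi$. Such a class would not be tautological. By Harer's bound $4g-4+n$ on the cohomological dimension \cite{Har}, this leaves at most $2g-1$ degrees open in genus $g\geq1$, however large $n$ is.

\subsection*{Plan of the paper}

Section~\ref{sec:graphs} recalls the Feynman rules and shows that the labels of the holes matter only through their classes in $K_0(\T(A))$.

Section~\ref{sec:cyclic} proves a vanishing theorem for the cyclic homology of certain algebras graded by real weights. In Section~\ref{sec:weights} we construct a filtration of $H(A)$ whose associated graded algebra is of this kind. A count of weights then shows that, if the radical of $H(A)$ has long non-zero products, all amplitudes of low degree vanish in a suitable gauge.

Section~\ref{sec:nakayama} treats a family of Nakayama algebras by deforming them to semisimple ones.

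Section~\ref{sec:proof} contains the proof of the Main Theorem. Auslander--Reiten theory lets us move the labels either to objects covered by Section~\ref{sec:weights} or to objects covered by Section~\ref{sec:nakayama}.

Corollaries, the case of odd inner products and an example are in Section~\ref{sec:final}.

\section{Ribbon graphs and cyclic $A_\infty$-categories}\label{sec:graphs}

We work over an algebraically closed field $k$ of characteristic zero. Vector spaces are $\Z/2$-graded and the Koszul sign rule is in force.

\subsection{The Feynman rules}

\begin{definition}
A \emph{cyclic category} $A$ is an $A_\infty$-category with finitely many objects and finite-dimensional morphism spaces, together with even, graded symmetric, non-degenerate pairings $A(X,Y)\otimes A(Y,X)\to k$ such that the forms
\[
S_e(a_1,\dots,a_e)=\langle m_{e-1}(a_1,\dots,a_{e-1}),a_e\rangle,\qquad e\geq2,
\]
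are cyclically invariant. Units are not required. The category is \emph{minimal} if $m_1=0$. We write $H(A)$ for the algebra $\bigoplus_{X,Y}H(A(X,Y))$.
\end{definition}

Let $C_e(A)$ be the span of the closed strings of $e$ composable morphisms, taken with reversed parity, modulo rotation. Let $\g_e$ be its dual. Contraction with the copairing defines a Lie bracket $\g_a\otimes\g_b\to\g_{a+b-2}$. The $A_\infty$ relations say that the odd element $S=\sum_e S_e$, called the \emph{potential}, satisfies $\{S,S\}=0$. We refer to \cite{K2,PS,HL} for these facts and for the signs.

Let $\Gamma$ be a connected ribbon graph of genus $g$, with $n$ numbered holes and all valences at least $3$. It has $\chi$ more edges than vertices, and its \emph{degree} is $i=\sum_v(\operatorname{val}v-3)$. Functions on oriented graphs form a complex which computes $H^*(\M_{g,n};k)$. Its differential $d$ sums over the expansions of a vertex.

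Label the holes by objects $X_1,\dots,X_n$, put $S_e$ on each $e$-valent vertex and the copairing on each edge, and contract. This defines a cochain $z_S(X_1,\dots,X_n)$; see \cite[\S10]{U} for the version with several objects. Kontsevich's basic identity is
\begin{equation}\label{eq:basic}
d\,z_S=\pm\tfrac12\,\partial_{\{S,S\}}\,z_S ,
\end{equation}
where $\partial$ denotes the derivative with respect to $S$ in the given direction. It holds for every odd $S$, with coefficients in any graded commutative ring. Indeed, the expansions of a vertex reproduce the brackets $\{S_a,S_b\}$ with $a,b\geq3$, while $\{S_2,-\}$ is an infinitesimal isometry and does not alter closed amplitudes. So $z_S$ is a cocycle when $\{S,S\}=0$. Its class is $Z_A(X_1,\dots,X_n)$, or briefly $Z_A$.

A \emph{gauge transformation} is a convergent composition of operators $\exp\{f,-\}$, with $f\in\g_e$ even and $e\geq3$. It induces an $A_\infty$-isomorphism. Applying \eqref{eq:basic} to $S+\varepsilon f$, with $\varepsilon$ an odd parameter, shows that $\partial_{\{S,f\}}z_S$ is exact. Thus $Z_A$ is gauge invariant, as in \cite{HL}.

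Put $\kappa_j=\pi_*(\psi_{n+1}^{j+1})$ as in \cite{AC}, and call the elements of the $k$-algebra generated by these classes \emph{$\kappa$-polynomials}.

\begin{proposition}[Igusa \cite{Ig}, Mondello \cite{Mo}]\label{prop:IM}
The classes $Z^i_A$ of one-dimensional algebras span the space of $\kappa$-polynomials of degree $i$. The cycle $W_{2r+3}$ of graphs with one vertex of valence $2r+3$, the others being trivalent, is dual to $2^{r+1}(2r+1)!!\,\kappa_r$.
\end{proposition}

\subsection{Gauge fixing}

Suppose that $S=S_p+S_{p+1}+\cdots$ with $p\in\{2,3\}$, and give $C(A)$ the differential transposed to $\{S_p,-\}$. For $p=3$ this is Connes' complex of the algebra $H(A)$, and $H_e(C(A))=HC_{e-1}(H(A))$. We use the following standard obstruction argument.

\begin{lemma}\label{lem:gauge}
For each $e>p$ let $K^e\subset C(A)$ be a graded subcomplex with $H_e(K^e)=0$. Assume that $\{\varphi,\psi\}$ vanishes on $K^{a+b-p}$ whenever $a,b>p$, the form $\varphi\in\g_a$ vanishes on $K^a$, and the form $\psi\in\g_b$ vanishes on $K^b$. Then, after a gauge transformation fixing $S_p$, each $S_e$ vanishes on $K^e$.
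\end{lemma}

\begin{proof}
Suppose this has been achieved below $e$. Then $\{S_p,S_e\}=-\frac12\sum\{S_a,S_b\}$, summed over $a+b=e+p$ with $a,b>p$, vanishes on $K^e$. So $S_e$ restricts to a cocycle on $K^e$, and agrees there with $\{S_p,f\}$ for an even $f\in\g_{e-p+2}$. The operator $\exp\{f,-\}$ subtracts $\{S_p,f\}$ from $S_e$ and leaves the lower terms unchanged.
\end{proof}

\begin{lemma}\label{lem:split}
Let $A$ be a cyclic category.
\begin{enumerate}
\item[(i)] $A$ has a minimal cyclic model with the same classes.
\item[(ii)] If $H(A)$ is unital, $Z_A$ does not change when a label is replaced by an object isomorphic to it in $H(A)$ through an even isomorphism.
\item[(iii)] If $H(A)$ is unital and its identities are decomposed into orthogonal even idempotents, there is a minimal cyclic category $A'$ whose objects are these idempotents, and which gives a minimal model of $A$ by forming direct sums. In particular $Z_A$ is the multilinear expansion of $Z_{A'}$.
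\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is the decomposition theorem of \cite{Kaj}. Write $A$ as the orthogonal sum of its cohomology and an acyclic complex. Apply Lemma~\ref{lem:gauge} with $p=2$, taking for $K^e$ the strings with at least one entry in the acyclic summand.

(ii), (iii) Assume $A$ minimal. Let $R\subset H(A)$ be the semisimple subalgebra spanned by the identities, the isomorphism and its inverse in case (ii), and by the idempotents in case (iii). The map from $C(A)$ to the complex of strings tensored over $R$ is a quasi-isomorphism, since $R$ is separable \cite{Kad}. Take its kernel for $K^e$. The forms vanishing on it are those for which elements of $R$ can be moved from one argument to the next, and they are closed under the bracket. So we may assume that $S$ is such a form. This gives (iii). For (ii), insert the isomorphism and its inverse at each corner of the hole.
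\end{proof}

We can always make $H(A)$ unital. For each object adjoin a strict unit $1$ and an element $t$ dual to it, and add to the potential the cubic terms $\langle 1\cdot a,b\rangle$ and $\langle1\cdot1,t\rangle$. Each new term has one more argument $1$ than arguments $t$. In a closed graph these occur equally often, so the amplitudes do not change.

Next apply Lemma~\ref{lem:split}(iii) to the central idempotents. If two holes carry labels from different blocks, then some edge separates two such holes and the amplitude is zero. Hence \emph{every $Z_A$ is a sum of classes of connected categories}.

\subsection{Twisted complexes}

Let $H(A)$ be unital. Twisted complexes over $A$ form a triangulated category \cite[Chapter~I]{Se}, whose idempotent completion is $\T=\T(A)$. Its suspension $\Sigma$ is the change of parity, and it is a Krull--Schmidt category. Any finite set of twisted complexes is again a cyclic category: the potential is obtained by translating the arguments of $S$ by the twisting elements. Thus the graded morphism spaces $\Hom^*$ of $\T$ carry non-degenerate invariant pairings.

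\begin{proposition}\label{prop:K0}
Let $\X$ be a finite set of indecomposables of $\T$ whose span in $K_0(\T)\otimes\Q$ contains the classes of the objects of $A$. There is a minimal cyclic category $B$ with objects $\X$ and with $H(B)=\bigoplus_{X,Y\in\X}\Hom^*(X,Y)$, such that every class $Z_A^i$ is a linear combination of classes $Z_B^i$.
\end{proposition}

\begin{proof}
The required relations in $K_0$ follow from finitely many exact triangles. Choose finitely many twisted complexes, including the objects of $A$, whose summands include $\X$ and all indecomposable summands of the terms of these triangles. Splitting them by Lemma~\ref{lem:split}(iii) gives a minimal cyclic category $A'$ with indecomposable objects and with $\T(A')=\T$.

Fix all labels but one in $A'$, and regard the class as a function $\zeta$ of the remaining label, which may be a twisted complex over $A'$. It is additive on direct sums. By Lemma~\ref{lem:split}(ii) it depends only on the isomorphism class of the label.

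Let $Y'\to Y\to Y''$ be one of the triangles, with its terms written as sums of objects of $A'$. Then $Y$ is isomorphic to the twisted complex $(Y'\oplus Y'',w)$, where $w$ is the connecting morphism. Rescaling $Y''$ is an isometry which replaces $w$ by $sw$, for any $s\neq0$. The amplitudes are polynomial in $s$, so they equal their values at $s=0$. Hence $\zeta(Y)=\zeta(Y')+\zeta(Y'')$.

We can therefore apply the relations to one label after another, and take for $B$ the full subcategory of $A'$ on $\X$.
\end{proof}

\section{Cyclic homology of weighted algebras}\label{sec:cyclic}

Let $G=\bigoplus_{s\in[0,1]}G_s$ be a finite-dimensional algebra which, besides its parity, is graded by real \emph{weights}. Write $\langle G_{\leq c}\rangle$ for the subalgebra generated by the elements of weight at most $c$.

\begin{proposition}\label{prop:HC}
Let $0<\delta\leq1$, and assume that
\begin{equation}\label{eq:fine}
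G_{1-c}\subset\langle G_{\leq\max(c,\delta)}\rangle\qquad\text{for all }c\geq0 .
\end{equation}
Then, for $e\geq4$, the group $H_e(C(G))$ vanishes in weights greater than $(e-2)(1+\delta)$.
\end{proposition}

If $G$ has several objects, the closed strings form a direct summand of the complex of all strings. So we may forget the objects.

\subsection{Short words}

Put $\rho=1+\delta$. Choose a homogeneous basis $x_1,x_2,\dots$ of $G_{\leq\rho/2}$, in order of non-decreasing weight, and call its elements \emph{letters}. They generate $G$ by \eqref{eq:fine}. Write $\theta(u)$ for the weight of a word $u$.

\begin{definition}
A word $u$ is \emph{short} if $\theta(u)+\theta(x)\leq\rho$ for every letter $x$ occurring in $u$. Let $M$ be the free non-unital algebra on the letters, modulo all words which are not short.
\end{definition}

Letters are short, and so are subwords of short words. A minimal non-short word $xuy$, with first letter $x$ and last letter $y$, satisfies $\theta(xu)+\theta(x)\leq\rho$ and $\theta(uy)+\theta(y)\leq\rho$. Adding these gives $\theta(xuy)\leq\rho$. So the relations of $M$ have weight at most $\rho$, as do its elements. Each further step of a minimal resolution of $k$ over $k\oplus M$ raises the weights by at most $\rho$. Hence
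\begin{equation}\label{eq:tor}
\Tor_m^{k\oplus M}(k,k)\ \text{ has weights at most }(m-1)\rho\qquad(m\geq2).
\end{equation}

The next proof removes dominated positions, in the manner of the study of circular arcs in \cite{AAFPP}.

\begin{lemma}\label{lem:monomial}
$H_e(C(M))$ vanishes in weights greater than $\lceil e/2\rceil\rho$.
\end{lemma}

\begin{proof}
The complex splits according to the cyclic word obtained by concatenating the entries of a string. Fix such a word, with $q$ letters and weight $W>0$. Repeat it periodically and index the gaps between its letters by $\Z$. Let $f(p)$ be the least $p'>p$ such that the word between $p$ and $p'$ is not short. The map $f$ is non-decreasing and $f(p+q)=f(p)+q$.

Call a non-empty $q$-periodic set $T\subset\Z$ \emph{admissible} if $p'<f(p)$ for all consecutive elements $p<p'$ of $T$. For a periodic set $P$, let $U(P)$ be the complex spanned by the admissible $T\subset P$, with $T$ in degree $|T/q\Z|$. Its differential is the alternating sum of the deletions of one residue class, inadmissible sets counting as zero. Our summand of $C(M)$ is the complex of coinvariants of $U(\Z)$ under the finite symmetry group of the cyclic word, acting with signs. So it suffices to study $U(\Z)$.

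Suppose that $f(P)\subset P$ and that $v\in P\setminus f(P)$. Let $v^-$ be the predecessor of $v$ in $P$. It is not congruent to $v$, because $P$ contains $f(P)$. For $p\in P$ we have $v^-<f(p)$ if and only if $v<f(p)$. Thus a set containing $v$ is admissible if and only if its union with $v^-+q\Z$ is. It follows that $U(P)/U(P\setminus(v+q\Z))$ is the cone of an isomorphism, hence acyclic.

Starting from $P=\Z$ and repeating this step, we reach a set $P=\{p_l\}_{l\in\Z}$, listed in increasing order, such that $f(P)=P$ and $U(P)\simeq U(\Z)$. Let $q'=|P/q\Z|$. On $P$ the map $f$ is a shift, $f(p_l)=p_{l+r}$. If $r=1$ then $U(P)=0$, so assume $r\geq2$.

Let $y_l$ be the letter ending at $p_l$, and $w_l$ the word between $p_l$ and $p_{l+r}$. Removing the last letter $y_{l+r}$ from $w_l$ leaves a short word containing $y_{l+1}$. Therefore
\[
\theta(w_l)-\theta(y_{l+r})+\theta(y_{l+1})\leq\rho .
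\]
Summing over $l$ modulo $q'$ gives $rW\leq q'\rho$.

Finally, $U(P)$ is spanned by the subdivisions of a cycle of length $q'$ into arcs of length less than $r$. Filter it by the length of the arc containing a fixed edge. In degree $e$, the graded pieces are homogeneous parts of the bar complex of $k[x]/(x^r)$ in degree $e-1$. The groups $\Tor_{2j}(k,k)$ and $\Tor_{2j+1}(k,k)$ of this algebra lie in lengths $jr$ and $jr+1$. So $H_e(U(P))\neq0$ implies $q'\leq\lceil e/2\rceil r$, and then $W\leq\lceil e/2\rceil\rho$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:HC}}

The \emph{content} of a word is the list of multiplicities of its letters. Order the contents lexicographically, beginning with the last, heaviest letter. Filter $G$ by the spans of the words of content at most a given one. This filtration is multiplicative, so it suffices to prove the statement for the associated graded algebra $\bar G$.

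Every non-short word $u$ vanishes in $\bar G$. This is clear if $\theta(u)>1$. If $\theta(u)=1-c$ with $c\geq0$, then $u$ contains a letter of weight greater than $c+\delta$. By \eqref{eq:fine} its value in $G$ is a combination of words in strictly lighter letters, and these have smaller content. Hence $\bar G=M/I$ for an ideal $I$ which is homogeneous for the content.

Following Quillen \cite{Q}, resolve $\bar G$ by the differential algebra $M\oplus\varepsilon I$, where $\varepsilon$ is odd, $\varepsilon^2=0$, and the differential takes $\varepsilon a$ to $a$. Its cyclic complex computes the homology of $C(\bar G)$. Filter this complex by the number $j$ of entries in $\varepsilon I$. A string of total degree $e$ then has $e-j$ entries. We check that each graded piece has no homology in degree $e$ and weight greater than $(e-2)\rho$.

For $j=0$ this follows from Lemma~\ref{lem:monomial}, since $\lceil e/2\rceil\leq e-2$. For $j\geq2$ there are at most $e-2$ entries, each of weight at most $\rho$. For $j=1$ the homology is $HH_{e-2}(k\oplus M,I)$. Filtering $I$ by word length shows that it is a subquotient of $I\otimes\Tor_{e-2}^{k\oplus M}(k,k)$. By \eqref{eq:tor} its weights are at most $\rho+(e-3)\rho$. \qed

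\section{A lower bound for the degree}\label{sec:weights}

In this section $B$ is a minimal cyclic category with unital algebra $\Lambda=H(B)$. Its objects are indecomposable and pairwise non-isomorphic, even up to shift. Let $J$ be the radical of $\Lambda$, so that $\Lambda/J$ is a product of graded division algebras, one for each object. Put $\tr a=\langle a,1\rangle$.

We assume that every object is the target of a non-zero element of $J$. Then $J^\perp\subset J$: otherwise the ideal $J^\perp$, which annihilates $J$, would contain the identity of an object.

\subsection{Maximal filtrations}

\begin{definition}
A \emph{filtration} of $\Lambda$ is a decreasing, left continuous family of graded subspaces $F^s$, $s\geq0$, such that
\[
F^0=\Lambda,\qquad F^sF^{s'}\subset F^{s+s'},\qquad F^s=0\ \text{ for }s>1 .
\]
The \emph{weight} $\theta(a)$ of $a\neq0$ is the largest $s$ with $a\in F^s$. List the weights of $G=\operatorname{gr}_F\Lambda$, with multiplicities, in increasing order. The filtration is \emph{maximal} if this list is lexicographically greatest.
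\end{definition}

Maximal filtrations exist. In a basis adapted to $F$, multiplicativity amounts to one closed linear inequality on the weights for each non-zero structure constant. Only finitely many such systems occur, so the possible lists form a compact set.

The extremal choice is in the spirit of Kempf's optimal subgroups \cite{Ke}. Comparing a filtration with its dual, as we do next, goes back to Iarrobino \cite{Ia}.

\begin{proposition}\label{prop:max}
A maximal filtration has the following properties.
\begin{enumerate}
\item[(i)] $F^{>0}=J$.
\item[(ii)] $(F^s)^\perp=F^{>1-s}$, so that $G_s$ and $G_{1-s}$ are dual.
\item[(iii)] $G_{1-c}\subset\langle G_{\leq c}\rangle$ for every $c>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The ideal $F^{>0}$ is nilpotent, hence contained in $J$. Equality holds for a rescaled radical filtration, and a maximal filtration has the least possible number of zero weights.

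(ii) For homogeneous $a\neq0$, let $\theta^*(a)$ be the largest $s$ with $\tr(aF^s)\neq0$. Then $\theta(a)+\theta^*(a)\leq1$. This sum is positive, because $\theta^*(a)=0$ means $a\in J^\perp\subset J$. Put
\[
\theta'(a)=\frac{\theta(a)}{\theta(a)+\theta^*(a)}\in[\theta(a),1].
\]
If $ab\neq0$, the symmetry of the trace gives $\theta^*(a)\geq\theta(b)+\theta^*(ab)$ and $\theta^*(b)\geq\theta(a)+\theta^*(ab)$. Hence, if $\theta(a)+\theta(b)>0$,
\[
\theta'(a)+\theta'(b)\leq\frac{\theta(a)+\theta(b)}{\theta(a)+\theta(b)+\theta^*(ab)}\leq\theta'(ab),
\]
and otherwise the left-hand side is zero. So the spans of the sets $\{\theta'\geq s\}$ form a filtration containing $F$. By maximality it equals $F$.

Thus $\theta(a)+\theta^*(a)=1$ whenever $\theta(a)>0$. In particular $J^\perp\subset F^1$, which gives $\theta^*(a)=1$ when $\theta(a)=0$. So $\theta+\theta^*=1$ identically, and this is (ii).

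(iii) We may assume $c<1/2$. Let $N\subset G_c$ be the orthogonal of $G_{1-c}\cap\langle G_{\leq c}\rangle$, and let $\tilde N$ be its preimage in $F^c$. Suppose that $N\neq0$. For a small $\eta>0$, assign the new weight $c+\eta$ to the homogeneous elements of $\tilde N$, and their old weight to all other homogeneous elements. Let $\tilde F^s$ be spanned by the products whose factors have total new weight at least $s$.

We claim that $\tilde F^s=0$ for $s>1$. Let $a_1\cdots a_m$ be a non-zero product of homogeneous elements. At most $\dim\Lambda$ factors have positive weight, so $\sum\theta(a_l)\leq1$ ranges over a finite set. For small $\eta$, the total new weight can therefore exceed $1$ only if $\sum\theta(a_l)=1$, every $\theta(a_l)$ is at most $c$, and some $a_j$ lies in $\tilde N$. In that case the product lies in $F^1=G_1$ and can be computed in $G$. For homogeneous $b\in G_0$ we get
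\[
\tr(a_1\cdots a_mb)=\pm\tr\bigl(a_j\cdot(a_{j+1}\cdots a_mba_1\cdots a_{j-1})\bigr)=0,
\]
since the bracket lies in $G_{1-c}\cap\langle G_{\leq c}\rangle$. By (ii) the product is zero, a contradiction.

So $\tilde F$ is a filtration. It satisfies $\tilde F^s\supset F^s$ for $s\leq c$, and $\tilde F^{>c}\supset\tilde N\supsetneq F^{>c}$. This contradicts the maximality of $F$.
\end{proof}

\subsection{Counting weights on a graph}

\begin{theorem}\label{thm:bound}
Let $0<\delta\leq1$. Suppose that, for a maximal filtration, every object of $B$ is the target of a homogeneous morphism $y$ with $0<\theta(y)\leq\delta$. Then
\[
Z_B^i=0\qquad\text{for }(1+2\delta)\,i<\chi .
\]
\end{theorem}

\begin{proof}
We first check \eqref{eq:fine}. For $c>0$ it follows from Proposition~\ref{prop:max}(iii). For $c=0$, note that the orthogonal of $G_1\cap\langle G_{\leq\delta}\rangle$ is a graded ideal of $G_0=\Lambda/J$. If it is non-zero, it contains the identity of some object. Take the morphism $y$ with this target, and $y^*\in G_{1-\theta(y)}$ with $\tr(yy^*)\neq0$. Both lie in $\langle G_{\leq\delta}\rangle$, which is a contradiction.

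Put $r_e=1+(e-3)(1+2\delta)$, and let $K^e\subset C(B)$ be spanned by the strings of total weight greater than $r_e$. For $e\geq4$ we have $r_e\geq(e-2)(1+\delta)$, so Proposition~\ref{prop:HC} gives $H_e(K^e)=0$. By Proposition~\ref{prop:max}(ii) the copairing lies in $\sum_sF^s\otimes F^{1-s}$. Since $r_a+r_b-1=r_{a+b-3}$, the hypothesis of Lemma~\ref{lem:gauge} on brackets holds with $p=3$.

We may thus assume that $S_e$ vanishes on arguments of total weight greater than $r_e$. For $e=3$ this is automatic. Now let a graph of degree $i$, with $V$ vertices and $V+\chi$ edges, have non-zero amplitude. Each edge supplies weight at least $1$, so
\[
V+\chi\leq\sum_vr_{\operatorname{val}v}=V+(1+2\delta)\,i .\qedhere
\]
\end{proof}

\section{Nakayama algebras}\label{sec:nakayama}

For $p\in\{1,2\}$ and $m\geq0$, let $\Lambda_{p,m}$ be the path algebra of the oriented cycle with $p$ vertices, modulo the paths of length $pm+1$. We regard it as a purely even category with $p$ objects. Thus $\Lambda_{1,m}=k[x]/(x^{m+1})$.

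\begin{proposition}\label{prop:nakayama}
If $B$ is a minimal cyclic category with $H(B)\cong\Lambda_{p,m}$, then every $Z^i_B$ is a $\kappa$-polynomial.
\end{proposition}

\begin{proof}
First note that the classes of a purely even category with semisimple cohomology are $\kappa$-polynomials. Indeed, Lemma~\ref{lem:split} reduces this to one-dimensional algebras, that is, to Proposition~\ref{prop:IM}. This settles the case $m=0$.

Let $m\geq1$ and $N=pm+1$. We need the known fact that $\Lambda_{p,m}$ has no odd cyclic homology, and recall its proof. By \cite{Sk}, the minimal bimodule resolution is generated in degrees $2j$ and $2j+1$ by the paths of lengths $jN$ and $jN+1$. Consider the part of the resulting Hochschild complex spanned by closed paths of length $q>0$.

If $N\nmid q$, it lies in degrees $2j$ and $2j+1$, where $j=\lfloor q/N\rfloor$. If $q=jN$, it is zero or consists of two copies of $k^p$, joined by $1+\sigma+\dots+\sigma^{N-1}$, where $\sigma$ rotates the vertices; this map is invertible. In positive length $HH_l\cong HC_l\oplus HC_{l-1}$ \cite[4.1.13]{Lod}, and length zero contributes the cyclic homology of $k^p$. Hence $H_e(C(B))=0$ for even $e$.

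Let $x$ be the sum of the arrows, and deform the relation $x^N=0$ to $x^N=sx$. This gives an algebra over $k[[s]]$ with the same basis of paths. Over an algebraic closure $k'$ of $k((s))$ it is a product of $p$ copies of $k'$ and $m$ algebras of $p\times p$ matrices. The trace takes equal values on closed paths of equal positive length, so its $k[[s]]$-linear extension is again a trace. After a change of basis the pairing is independent of $s$, and we obtain a family $S_3(s)$ with $\{S_3(s),S_3(s)\}=0$.

We extend $S_3(s)$ to a potential $S(s)$ with $S(0)=S$, order by order in $s$. As $B$ is purely even, potentials have only terms of odd length. The obstruction at each order is a cocycle for $\{S,-\}$ with terms of even lengths $e\geq6$. Since $H_e(C(B))=0$, it can be removed, by induction on the length, by corrections of odd lengths at least $5$.

The class of $S(s)$ has coefficients in $k[[s]]$ and is a $\kappa$-polynomial over $k'$. So its value at $s=0$ is a $\kappa$-polynomial.
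\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Let $A$ be connected and $\T=\T(A)$. We write $X\sim Y$, and call $X$ and $Y$ \emph{equivalent}, if $Y$ is isomorphic to $X$ or to $\Sigma X$. Morphisms in this section are homogeneous, of either parity.

\subsection{The Auslander--Reiten tree}

The pairing shows that the Serre functor of $\T$ is the identity. By \cite[I.2]{RV}, every indecomposable $X$ has an Auslander--Reiten triangle
\[
\Sigma X\xrightarrow{\ u\ }E(X)\xrightarrow{\ v\ }X\xrightarrow{\ t\ }X .
\]
We use the following facts from \cite[I.4]{Hap} (see also \cite[\S3]{Am}).
\begin{itemize}
\item The morphism $t$ is non-zero and kills radical morphisms. Thus every radical morphism to $X$ factors through $v$.
\item The components of $u$ and $v$ are irreducible. The components of either map may be prescribed to be any irreducible morphisms which are independent modulo the square of the radical.
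\item If $Y$ is an indecomposable summand of $E(X)$, then $\Sigma X$ is a summand of $E(Y)$.
\end{itemize}
For an indecomposable $W$, the long exact sequence gives
\begin{equation}\label{eq:dim}
2\dim\Hom^*(W,X)-\dim\Hom^*(W,E(X))=
\begin{cases}0&\text{if }W\not\sim X,\\ 2\epsilon_X&\text{if }W\sim X.\end{cases}
\end{equation}
Here $\epsilon_X$ is the dimension of $\End^*(X)$ modulo its radical. It is $2$ if $X\cong\Sigma X$, and $1$ otherwise.

Starting from an indecomposable $X$, we build a tree with vertices $w$ labelled by indecomposables $X_w$. The root has label $X$, and the neighbours of each vertex $w$ are labelled, up to equivalence, by the summands of $E(X_w)$, with multiplicities. This labelled tree is unique up to equivalence of labels. In particular, if $X_w\sim X_{w'}$, an automorphism of the tree takes $w$ to $w'$. Since $[\Sigma X]=-[X]$, in $K_0(\T)\otimes\Q$ we have
\begin{equation}\label{eq:mesh}
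\sum_{w'\text{ adjacent to }w}\pm[X_{w'}]=0\qquad\text{for every }w .
\end{equation}

The following dichotomy is the usual application of subadditive functions; compare \cite{HPR,Sch}.

\begin{lemma}\label{lem:tree}
Consider the trees of the indecomposable summands of the objects of $A$. Either one of them is an ADE diagram, and every indecomposable of $\T$ is equivalent to one of its labels, or each of them is a half-line with pairwise inequivalent labels.
\end{lemma}

\begin{proof}
Let $L$ be the sum of the objects of $A$, and put $d(w)=\dim\Hom^*(L,X_w)$. This is positive, because $L$ generates $\T$. By \eqref{eq:dim}, $2d(w)$ is at least the sum of the values of $d$ at the neighbours of $w$, with strict inequality at the root. A tree carrying such a function is an ADE diagram or a half-line \cite{HPR}.

Suppose that the tree is finite and that the indecomposable $W$ is not equivalent to a label. Factoring repeatedly through the maps $v$, we see that any morphism from $W$ to a label factors through arbitrarily long products of radical morphisms between labels. So it is zero. By duality there are no morphisms in the opposite direction either. As $A$ is connected, all summands of $L$ are equivalent to labels. Then $\Hom^*(L,W)=0$, which is absurd.

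A half-line has no non-trivial automorphism, so its labels are inequivalent.
\end{proof}

The two alternatives correspond to cases (a) and (b) of the Main Theorem.

\subsection{Infinite type}

\begin{lemma}\label{lem:tube}
Let $L_1,L_2,\dots$ be the labels of a half-line, starting from its end. For $N\geq2$, some product of $N-1$ radical endomorphisms of $L_N$ is non-zero.
\end{lemma}

\begin{proof}
Choose irreducible morphisms $f^0_j\colon L_{j+1}\to L_j$. Given the family $(f_j^r)_j$, define $g_j^r\colon L_j\to L_{j+1}$ and $f_{j-1}^{r+1}$ by induction on $j$, requiring that
\[
v=(g^r_{j-1},f^r_j),\qquad u=(f^{r+1}_{j-1},g^r_j)
\]
be the maps of an Auslander--Reiten triangle of $L_j$. Terms with lower index $0$ are omitted. Thus
\begin{equation}\label{eq:fg}
f_j^rg_j^r=\pm g^r_{j-1}f^{r+1}_{j-1}.
\end{equation}
Put $y_r=g^{r-1}_{N-1}f^r_{N-1}$. Moving every $g$ to the left by \eqref{eq:fg}, we get
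\[
y_1\cdots y_{N-1}=\pm\bigl(g^0_{N-1}g^1_{N-2}\cdots g_1^{N-2}\bigr)\bigl(f_1^{N-1}f_2^{N-1}\cdots f^{N-1}_{N-1}\bigr).
\]

The second bracket is non-zero, by the classical argument for sectional paths. Fix $r$ and drop it from the notation. We claim that $f_1\cdots f_j\varphi=0$ implies that $\varphi$ factors through $g_j$. Indeed, by induction $f_j\varphi=g_{j-1}\psi$ for some $\psi$. So $v$ kills $(-\psi,\varphi)$, which therefore factors through $u$. The identity of $L_N$ does not factor through $g_{N-1}$, so $f_1\cdots f_{N-1}\neq0$.

It remains to show that $g_j^r$ is injective on $\Hom^*(L_N,L_j)$ for $j<N$. If $g^r_j\varphi=0$, then $f^{r+1}_{j-1}\varphi=0$, by \eqref{eq:fg} and induction on $j$. So $u\varphi=0$, and $\varphi$ factors through $t$. Since $L_N\not\sim L_j$, this forces $\varphi=0$.
\end{proof}

\begin{proof}[Proof of part (b)]
Let $N\geq3$ be odd. On a half-line, \eqref{eq:mesh} gives $[L_j]=0$ for even $j$ and $[L_j]=\pm[L_N]$ for odd $j$. Let $\X$ consist of the objects $L_N$ of the trees in Lemma~\ref{lem:tree}, one from each equivalence class. Proposition~\ref{prop:K0} applies to $\X$ and gives a category $B$.

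For a maximal filtration of $H(B)$, the $N-1$ endomorphisms in Lemma~\ref{lem:tube} have positive weights with sum at most $1$. So Theorem~\ref{thm:bound} applies with $\delta=1/(N-1)$, and $Z^i_A=0$ for $i<\frac{N-1}{N+1}\chi$. Now let $N$ tend to infinity.
\end{proof}

\subsection{Finite type}

Assume now that the tree is an ADE diagram $\Delta$.

\begin{lemma}\label{lem:dynkin}
Either $K_0(\T)\otimes\Q=0$, or this space is spanned by a set $\X$ of one or two indecomposables whose algebra of morphisms is some $\Lambda_{p,m}$. The first alternative holds for $A_{2l}$, $E_6$ and $E_8$.
\end{lemma}

\begin{proof}
Relation \eqref{eq:mesh} at a leaf kills the class of its neighbour. Working inwards from the leaves, one finds that all classes vanish for $A_{2l}$, $E_6$ and $E_8$. For $A_{2l+1}$ they are multiples of the class of an end. For $E_7$ they are multiples of the class of the end of the longest arm. For $D_l$ they are spanned by two leaves adjacent to the branch vertex. Note also that $[X]\neq0$ implies $\epsilon_X=1$.

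\emph{Type $A_l$ with $l$ odd, and type $E_7$.} Let $X$ be the label of the end just mentioned, and assume $[X]\neq0$. By \eqref{eq:dim}, the function $w\mapsto\dim\Hom^*(X,X_w)$ is twice the inverse Cartan matrix applied to the indicator function of $\{w:X_w\sim X\}$.

For $A_1$ this gives $\End^*(X)=k$. For $A_l$ with $l\geq3$ the two ends must be equivalent, since otherwise $\dim\End^*(X)=2l/(l+1)$ would not be an integer. Then $\dim\End^*(X)=2$, so $\End^*(X)=k[t]/(t^2)$.

For $E_7$ we get $\dim\End^*(X)=2\cdot\frac32=3$. The odd part carries a symplectic form, while $1$ and $t$ are even. So the algebra is purely even. The pairing is non-degenerate on the radical modulo $t$, whence $\End^*(X)=k[x]/(x^3)$.

\emph{Type $D_l$.} Let $X_a$ and $X_b$ be the labels of the two leaves, $Y_1$ that of the branch vertex, and $Y_2,\dots,Y_{l-2}$ those of the remaining arm. We may assume that neither $X_a$ nor $X_b$ is equivalent to a $Y_j$. This is automatic for $l\geq5$. For $l=4$ it can be arranged by the choice of the two leaves, unless all three leaves are equivalent. In that case \eqref{eq:mesh} at the branch vertex gives $K_0(\T)\otimes\Q=0$.

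If $X_a\cong\Sigma X_a$, then $Y_1$ and $E(Y_1)$ are isomorphic to their shifts. This forces $X_b\cong\Sigma X_b$, and again $K_0(\T)\otimes\Q=0$. So we may assume $\epsilon_{X_a}=\epsilon_{X_b}=1$.

Let $W$ be $X_a$ or $X_b$. We claim that every morphism $W\to Y_j$, $j\geq2$, factors through any given irreducible $g\colon Y_{j-1}\to Y_j$. Complete $g$ to an Auslander--Reiten triangle of $Y_j$, with $v=(g,f')$ and $u=(f,g')$. The morphism has the form $g\varphi+f'\varphi'$, the second term being absent at the end of the arm. By descending induction on $j$, the morphism $\varphi'$ factors through $g'$. Since $f'g'=\pm gf$, the claim follows.

At $Y_1$ write $v=(g_a,g_b,f')$, where $g_a$ and $g_b$ have sources $X_a$ and $X_b$. The same computation shows that every morphism $W\to Y_1$ factors through $(g_a,g_b)$. Let $p_a\colon Y_1\to X_a$ be the map following $g_a$ in the triangle of $X_a$. Every radical morphism $W\to X_a$ factors through $p_a$, and $p_ag_a=0$. So it factors through $x_a=p_ag_b\colon X_b\to X_a$. Symmetrically we obtain $x_b\colon X_a\to X_b$. Hence the radical of the algebra of morphisms is generated by $x_a$ and $x_b$.

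If $X_a\sim X_b$, take $\X=\{X_a\}$. Then $\End^*(X_a)=k[z]/(z^{m+1})$ with $z$ homogeneous. When $m\geq1$ the element $z$ is even. Otherwise $\tr z^m\neq0$ would force $m$ to be even, and then $\tr(z\cdot z^{m-1})=-\tr(z^{m-1}\cdot z)$, a contradiction.

If $X_a\not\sim X_b$, take $\X=\{X_a,X_b\}$, shifting $X_b$ so that $x_a$ is even. Now $\End^*(X_a)=k[z]/(z^{m+1})$ with $z=x_ax_b$. By the symmetry of the trace, the same $m$ occurs for $X_b$. Paths of length $2m+1$ are orthogonal to everything, hence zero. If $m\geq1$ then $z$ is even as before, and so is $x_b$. The algebra is therefore $\Lambda_{2,m}$.
\end{proof}

\begin{proof}[Proof of part (a)]
By Lemma~\ref{lem:dynkin} and Propositions~\ref{prop:K0} and~\ref{prop:nakayama}, every $Z_A^i$ is a $\kappa$-polynomial, and $Z_A=0$ for $A_{2l}$, $E_6$ and $E_8$.

For the bound on the degree we may assume $h\geq3$. We use Riedtmann's covering theorem, in the form of \cite[\S5.1]{Am}. It provides a functor $\Phi$ from the mesh category of $\Z\Delta$ onto the indecomposables of $\T$, which takes arrows to irreducible morphisms and induces bijections
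\[
\bigoplus_{\Phi z=\Phi y}\Hom(x,z)\longrightarrow\Hom(\Phi x,\Phi y).
\]
In the mesh category all paths of length $h-1$ vanish, and every vertex is the end of a non-zero path of length $h-2$.

Apply Proposition~\ref{prop:K0} to a set of representatives of all equivalence classes of indecomposables. The radical of $H(B)$ satisfies $J^{h-1}=0$, so $F^s=J^{\lceil s(h-2)\rceil}$ is a filtration. Consequently all positive weights of a maximal filtration are at least $1/(h-2)$. Each object is the target of a non-zero product of $h-2$ radical morphisms, and these must then have weight exactly $1/(h-2)$. Theorem~\ref{thm:bound} with $\delta=1/(h-2)$ gives $Z_A^i=0$ for $i<(1-2/h)\chi$.
\end{proof}

\section{Examples and Applications}\label{sec:final}

Every Kontsevich class is a sum of classes of connected categories. So the Main Theorem and Proposition~\ref{prop:IM} give the following.

\begin{corollary}\label{cor:span}
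For $i<2g-2+n$, the classes $Z_A^i$ of all finite-dimensional cyclic $A_\infty$-algebras and categories span exactly the $\kappa$-polynomials in $H^i(\M_{g,n};k)$.
\end{corollary}

\begin{corollary}\label{cor:taut}
In any degree, a linear combination of Kontsevich classes is tautological if and only if it is a $\kappa$-polynomial. Thus \eqref{eq:span} holds.
\end{corollary}

\begin{proof}
By Looijenga \cite{Loo} and Ionel \cite{Io}, tautological classes on $\M_{g,n}$ vanish in cohomological degrees above $\max(2g-2,0)$. This number is less than $\chi$.
\end{proof}

\subsection{A geometrical interpretation}

Corollary~\ref{cor:span} says that, in codimension less than $\chi$, every cycle obtained from these Feynman rules is homologous to a combination of the cycles $W_{m_*}$ of the Kontsevich model. In particular its class is invariant under permutations of the marked points, even when the holes carry different labels.

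The range is wide enough to exclude a known non-tautological algebraic cycle. Van Zelm \cite{vZ} proved that the class of the bielliptic locus in $H^{22}(\M_{12})$ is not tautological. Neither is its pull-back to $\M_{12,1}$, as one sees by multiplying by $\psi_1$ and pushing forward. Here $\chi=23$, so this pull-back is not a linear combination of Kontsevich classes.

The number $1-2/h$ is the central charge of the simple singularity with Coxeter number $h$. The Main Theorem is thus analogous to the ADE classification of $N=2$ superconformal theories with $\hat c<1$; see \cite{CV}. For a related result on smooth proper $\Z$-graded Calabi--Yau categories, see Brav, Gao and Wang \cite{BGW}, who show that their dimension is non-negative, and zero only in the semisimple case.

\subsection{Odd inner products}

An odd invariant inner product gives classes with coefficients in a rank one local system \cite{AT}, which is trivial once the holes are numbered.

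\begin{corollary}
If the inner product of $A$ is odd, then $Z_A^i=0$ for $i<2g-2+n$.
\end{corollary}

\begin{proof}
The potential is now even and the bracket odd. With this change of parities, Lemmas~\ref{lem:gauge} and~\ref{lem:split}, the reduction to connected categories, Proposition~\ref{prop:K0} and Theorem~\ref{thm:bound} hold with the same proofs. The Auslander--Reiten triangles take the form $X\to E(X)\to X\to\Sigma X$. This does not affect Lemmas~\ref{lem:tree} and~\ref{lem:tube}, which involve objects only up to shift.

The labels can now be chosen so that $E(X_w)$ is the sum of the labels of the neighbours of $w$. So \eqref{eq:mesh} is replaced by $2[X_w]=\sum_{w'}[X_{w'}]$. For an ADE diagram the Cartan matrix is invertible, whence $K_0(\T)\otimes\Q=0$ and $Z_A=0$. For a half-line $[L_j]=j[L_1]$, and the proof of part (b) applies.
\end{proof}

\subsection{Example computation: the dual numbers}

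Fix $j\geq2$. Give $A_\varepsilon=k[t]/(t^2-\varepsilon^2)$ the trace with $\tr1=0$ and $\tr t=1$. Add to the cubic potential the single term
\[
S_{2j+1}(a_1,\dots,a_{2j+1})=\tr a_1\cdots\tr a_{2j+1}.
\]
Its bracket with itself vanishes because $\tr1=0$. Its bracket with $S_3$ could be non-zero only on a string with one entry $1$ and all the others $t$, and there the two terms cancel. So this is a potential.

For $\varepsilon\neq0$ the idempotents $e_\pm=(1\pm t/\varepsilon)/2$ have traces $\mu_\pm=\pm1/(2\varepsilon)$. Split $A_\varepsilon$ by Lemma~\ref{lem:split}(iii). The gauge transformation can be chosen to create no terms of length between $4$ and $2j$, and it changes $S_{2j+1}$ by a coboundary. So it preserves the values $\mu_\pm^{2j+1}$ of $S_{2j+1}$ on the cycles $e_\pm^{\otimes(2j+1)}$.

In each one-dimensional summand a trivalent vertex contributes $\mu_\pm$ and an edge $\mu_\pm^{-1}$. Up to an overall sign, therefore,
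\[
Z^{2j-2}_{A_\varepsilon}=\bigl(\mu_+^{2j-\chi}+\mu_-^{2j-\chi}\bigr)[W_{2j+1}].
\]
Take $(g,n)=(j,2)$, so that $\chi=2j$. The left-hand side is polynomial in $\varepsilon$, and we obtain
\[
Z^{2j-2}_{A_0}=\pm2^{j+1}(2j-1)!!\,\kappa_{j-1}\in H^{2j-2}(\M_{j,2}).
\]
On this space $\kappa_{j-1}=\psi_1^{j-1}+\psi_2^{j-1}$ by \cite{Loo}, and this class is non-zero by \cite{BSZ}.

So the local, non-semisimple algebra $A_0$ has a non-zero class in degree $(1-1/j)\chi$. By the Main Theorem it is of Dynkin type, with $h\leq2j$. Already for $j=2$, that is, in degree $\chi/2$, Kontsevich classes are not determined by the simple direct factors of the algebra.

\begin{thebibliography}{99}\small

\bibitem{AAFPP} M.~Adamaszek, H.~Adams, F.~Frick, C.~Peterson, C.~Previte-Johnson, \emph{Nerve complexes of circular arcs}, Discrete Comput. Geom. 56 (2016).

\bibitem{Am} C.~Amiot, \emph{On the structure of triangulated categories with finitely many indecomposables}, arXiv:math/0612141.

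\bibitem{AT} L.~Amorim, J.~Tu, \emph{Tensor product of cyclic $A_\infty$-algebras and their Kontsevich classes}, arXiv:1311.4073.

\bibitem{AC} E.~Arbarello, M.~Cornalba, \emph{Combinatorial and algebro-geometric cohomology classes on the moduli spaces of curves}, J. Algebraic Geom. 5 (1996).

\bibitem{BGW} C.~Brav, Y.~Gao, Z.~Wang, \emph{Calabi--Yau dimension and Hochschild traces}, arXiv:2612.28036.

\bibitem{BSZ} A.~Buryak, S.~Shadrin, D.~Zvonkine, \emph{Top tautological group of $\M_{g,n}$}, arXiv:1312.2775.

\bibitem{CV} S.~Cecotti, C.~Vafa, \emph{On classification of $N=2$ supersymmetric theories}, Comm. Math. Phys. 158 (1993).

\bibitem{DFIZ} P.~Di~Francesco, C.~Itzykson, J.-B.~Zuber, \emph{Polynomial averages in the Kontsevich model}, Comm. Math. Phys. 151 (1993).

\bibitem{FM} D.~Fiorenza, R.~Murri, \emph{Matrix integrals and Feynman diagrams in the Kontsevich model}, Adv. Theor. Math. Phys. 7 (2003).

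\bibitem{HL} A.~Hamilton, A.~Lazarev, \emph{Characteristic classes of $A_\infty$-algebras}, arXiv:0801.0904.

\bibitem{Hap} D.~Happel, \emph{Triangulated categories in the representation theory of finite-dimensional algebras}, Cambridge University Press, 1988.

\bibitem{HPR} D.~Happel, U.~Preiser, C.~M.~Ringel, \emph{Vinberg's characterization of Dynkin diagrams using subadditive functions with application to $D\mathrm{Tr}$-periodic modules}, Lecture Notes in Math. 832 (1980).

\bibitem{Har} J.~Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986).

\bibitem{Ia} A.~Iarrobino, \emph{Associated graded algebra of a Gorenstein Artin algebra}, Mem. Amer. Math. Soc. 107 (1994).

\bibitem{Ig} K.~Igusa, \emph{Graph cohomology and Kontsevich cycles}, Topology 43 (2004).

\bibitem{Io} E.-N.~Ionel, \emph{Topological recursive relations in $H^{2g}(\M_{g,n})$}, Invent. Math. 148 (2002).

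\bibitem{Kad} L.~Kadison, \emph{A relative cyclic cohomology theory useful for computations}, C. R. Acad. Sci. Paris 308 (1989).

\bibitem{Kaj} H.~Kajiura, \emph{Noncommutative homotopy algebras associated with open strings}, Rev. Math. Phys. 19 (2007).

\bibitem{Ke} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem{K1} M.~Kontsevich, \emph{Intersection theory on the moduli space of curves and the matrix Airy function}, Comm. Math. Phys. 147 (1992).

\bibitem{K2} M.~Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol.~II, Birkh\"auser, 1994.

\bibitem{Lod} J.-L.~Loday, \emph{Cyclic homology}, Springer, 1992.

\bibitem{Loo} E.~Looijenga, \emph{On the tautological ring of $\M_g$}, Invent. Math. 121 (1995).

\bibitem{Mo} G.~Mondello, \emph{Combinatorial classes on $\overline{\M}_{g,n}$ are tautological}, arXiv:math/0303207.

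\bibitem{PS} M.~Penkava, A.~Schwarz, \emph{$A_\infty$ algebras and the cohomology of moduli spaces}, arXiv:hep-th/9408064.

\bibitem{Q} D.~Quillen, \emph{Cyclic cohomology and algebra extensions}, K-Theory 3 (1989).

\bibitem{RV} I.~Reiten, M.~Van den Bergh, \emph{Noetherian hereditary abelian categories satisfying Serre duality}, J. Amer. Math. Soc. 15 (2002).

\bibitem{Sch} S.~Scherotzke, \emph{Finite and bounded Auslander--Reiten components in the derived category}, arXiv:0902.0518.

\bibitem{Se} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem{Sk} E.~Sk\"oldberg, \emph{The Hochschild homology of truncated and quadratic monomial algebras}, J. London Math. Soc. 59 (1999).

\bibitem{U} J.~Ulmer, \emph{Open-closed string field theory from Calabi--Yau categories and its applications to enumerative geometry}, arXiv:2603.18186.

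\bibitem{vZ} J.~van Zelm, \emph{Nontautological bielliptic cycles}, arXiv:1612.01206.

\end{thebibliography}

\end{document}
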